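\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\Rb}{\overline{\mathcal R}}
\newcommand{\m}{\mathfrak m}
\newcommand{\PO}{\mathfrak{PO}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\vdim}{\operatorname{vdim}}

\title{Lagrangian Floer theory in normal crossing divisor complements}
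\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Floer theory is constructed for compact Lagrangians in the complement of an arbitrary simple normal crossing symplectic divisor. No sign condition is imposed on the divisor, and the Lagrangians need not be monotone or rational. We obtain a curved filtered $A_\infty$ category over the Novikov field, and prove that its Floer homology groups are independent of choices and invariant under Hamiltonian isotopy. This extends a theorem of Daemi and Fukaya on monotone Lagrangians in smooth divisor complements. The proof combines stabilizing divisors with a logarithmic compactness theorem, and uses no virtual fundamental chains.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Lagrangian Floer homology is defined by counting holomorphic strips. In an open symplectic manifold one has to control the strips that escape to infinity, and this control usually comes from convexity of the end. Daemi and Fukaya \cite{DF1,DF2,DF3} showed that convexity is unnecessary if the manifold is the complement of a smooth symplectic divisor and the Lagrangians are monotone in that complement.

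In this paper we remove both the smoothness of the divisor and the monotonicity of the Lagrangians. Without monotonicity, disc bubbles obstruct the Floer differential. The general result therefore takes the form of a curved $A_\infty$ category, as it does for closed manifolds \cite{FOOO}.

\subsection{Statement of Results}

Let $(X,\omega)$ be a closed symplectic manifold of dimension $2n$.

\begin{definition}[\cite{TMZ}]
A \emph{normal crossing divisor} is a finite transverse family $D=\{D_i\}$ of closed codimension two submanifolds such that every intersection $D_I=\bigcap_{i\in I}D_i$ is symplectic, and its symplectic orientation is its intersection orientation. We also write $D$ for the union.
\end{definition}

All Lagrangians are closed, connected, oriented and spin. Hamiltonian isotopies in $X\setminus D$ are compactly supported and transport spin structures. A finite family of Lagrangians is \emph{in general position} if its members are pairwise transverse and no three meet.

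Let $\Lambda$ be the field of series $\sum a_iT^{\lambda_i}$ with $a_i\in\Q$, $\lambda_i\in\R$ and $\lambda_i\to\infty$. The series with nonnegative exponents form $\Lambda_0$, and those with positive exponents form $\Lambda_+$.

\begin{definition}
A \emph{filtered category} is a $\Z/2$-graded curved $A_\infty$ category over $\Lambda$ with finite bases of its morphism spaces, such that the exponents of all structure constants lie in a discrete submonoid of $\R_{\ge0}$ and $\m_0\equiv0$ modulo $\Lambda_+$. Its \emph{reduction} modulo $\Lambda_+$ is an $A_\infty$ category over $\Q$. A \emph{brane} on an object $a$ is an odd element $b\in\hom(a,a)$, with coefficients in $\Lambda_+$, such that $\sum_k\m_k(b,\dots,b)=0$.
\end{definition}

Inserting the elements $b$ in all possible ways makes the branes into an uncurved $A_\infty$ category \cite{FOOO}. We write $HF$ for the cohomology of its morphism complexes.

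\begin{introthm}\label{thm1}
Let $D$ be a normal crossing divisor, $\LL$ a finite family of Lagrangians in general position in $X\setminus D$, and $\lambda\in\Lambda_+$. There is a filtered category $\cF_\lambda(\LL;X\setminus D)$ with object set $\LL$, whose operations count polygons in $X\setminus D$, with the following properties.
\begin{enumerate}
\item Its category of branes is cohomologically unital. It is independent of all auxiliary choices, up to zigzags of quasi-equivalences that preserve the underlying Lagrangians. Subfamilies of $\LL$ give full subcategories.
\item For branes on distinct $L_0,L_1\in\LL$,
\[\dim_\Lambda HF((L_0,b_0),(L_1,b_1))\le\#(L_0\cap L_1).\]
\item The reduction of $\hom(L,L)$ has cohomology $H^*(L;\Q)$. For every brane $b$ on $L$, a spectral sequence with first page $H^*(L;\Q)\otimes\operatorname{gr}\Lambda$ converges to $HF((L,b),(L,b))$.
\item If $L,L'\in\LL$ are Hamiltonian isotopic in $X\setminus D$, every brane on $L$ is isomorphic to a brane on $L'$.
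\end{enumerate}
\end{introthm}

To first order, $\lambda$ subtracts $\lambda$ times the unit from $\m_0$. Thus branes play the role of the weak bounding cochains with potential $\lambda$ in \cite{FOOO}.

Following \cite{DF1}, we call $L$ \emph{monotone in $X\setminus D$} if $\omega=c\mu$ on $\pi_2(X\setminus D,L)$ for some $c>0$, where $\mu$ is the Maslov index.

\begin{introthm}\label{thm2}
Let $D$ be a normal crossing divisor. A Lagrangian $L$ that is monotone in $X\setminus D$ has an invariant $\PO(L)\in\Q\,T^{2c}$, and $b=0$ is a brane on $L$ for $\lambda=\PO(L)$. This invariant is preserved by Hamiltonian isotopies in $X\setminus D$, and vanishes if the minimal Maslov number exceeds $2$.

If $L_0,L_1$ are monotone in $X\setminus D$ and $\PO(L_0)=\PO(L_1)$, there is a $\Lambda$-vector space $HF(L_0,L_1;X\setminus D)$ whose isomorphism class depends only on their Hamiltonian isotopy classes in $X\setminus D$. Its dimension is at most $\#(L_0\cap L_1)$ when they are transverse. When $L_0=L_1$, it is the limit of the spectral sequence in Theorem \ref{thm1}(3).
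\end{introthm}

For smooth $D$, Theorem \ref{thm2} gives the statement of \cite[Theorem 1]{DF1}. Neither hypothesis of the next corollary implies monotonicity.

\begin{introcor}\label{cor3}
Let $D$ be a normal crossing divisor, or let $X$ be K\"ahler and $D$ any nowhere dense closed analytic subset. Let $L'$ be Hamiltonian isotopic to $L$ in $X\setminus D$.
\begin{enumerate}
\item If $\omega$ vanishes on $\pi_2(X\setminus D,L)$ and $L'$ is transverse to $L$, then $\#(L\cap L')\ge\dim H^*(L;\Q)$.
\item If $\mu$ vanishes on $\pi_2(X\setminus D,L)$ and $H^2(L;\Q)=0$, then $L\cap L'\neq\emptyset$.
\end{enumerate}
\end{introcor}

Floer homology in closed manifolds was defined by Floer \cite{Fl} in the absence of discs, by Oh \cite{Oh} in the monotone case, and by Fukaya, Oh, Ohta and Ono \cite{FOOO} in general. See \cite{AFOOO} for the category and \cite{Ra} for integer coefficients. For divisor complements without a sign condition, the strongest earlier result that we know is \cite[Theorem 1]{DF3}, where $D$ is smooth and the Lagrangians are monotone. Section 6 of that paper conjectures curved $A_\infty$ structures for general Lagrangians (Conjectures 6.1 and 6.3), and the extension of the whole theory to normal crossing divisors. Theorem \ref{thm1} establishes these extensions in a cohomologically unital model.

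Our construction has two limitations. Like that of \cite{DF3}, it needs rational coefficients. Also, we do not prove that our groups are isomorphic to those of \cite{DF3} in the case where both are defined.

\section{Main idea of the construction}

A sequence of holomorphic polygons in $X\setminus D$ can converge in $X$ to a curve with spheres inside $D$. These spheres may have negative degree, and they may be multiply covered. We need perturbations for which such limits occur in codimension two.

We enlarge $D$ to a normal crossing divisor $E=D\cup H$, where $H$ consists of many Donaldson hypersurfaces, and we mark the points where a polygon meets $H$. Every nonconstant sphere in a limit then has a stable domain. It can be made regular by an inhomogeneous term that is logarithmic along $E$.

The limit also remembers how the equations of $E$ degenerate. This information is a limit of monomials in the gluing parameters of the nodes, so it lies in the boundary of a toric variety. That boundary has complex codimension at least one, however complicated the crossings are. Consequently no spheres appear in moduli spaces of dimension at most one, and no gluing theorem for spheres is needed. For invariance, we show that hypersurfaces can be added to $H$ without changing the theory, and that any two choices of $H$ are related by additions and deformations.

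Several ingredients come from earlier work. Stabilizing divisors are due to Cieliebak and Mohnke \cite{CM}. They were combined with inhomogeneous terms by Ionel and Parker \cite{IP}, and applied to rational Lagrangians in closed manifolds by Charest and Woodward \cite{CW} and, for multiple cuts, by Venugopalan and Woodward \cite{VW}. The use of many homologous divisors, and our way of organizing the curved category, come from Perutz and Sheridan \cite{PS}, who work under convexity and semipositivity assumptions.

Logarithmic limits of closed curves and logarithmic versions of the perturbations of \cite{RT} are due to Tehrani \cite{T1,T2}, who proves transversality at simple maps. Parker \cite{Pa} constructs virtual classes for closed curves relative to such divisors. Our description of logarithmic maps as sections follows the algebraic viewpoint of Abramovich and Wise \cite{AW}.

We use without proof the standard analysis of Floer theory \cite{MS,Se}: Gromov--Floer compactness in a closed manifold, gluing of regular solutions along nondegenerate strip-like ends, and orientations.

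\section{Divisors and Almost Complex Structures}

\subsection{Logarithmic vector fields}

Let $E=\{E_i\}_{i\in S}$ be a normal crossing divisor. \emph{Defining sections} for $E$ are sections $s_i$ of complex line bundles $\cO_i\to X$ that vanish transversely and positively along $E_i$, and nowhere else. Put $G=(\C^*)^S$, and let $P\to X$ be the principal $G$-bundle of tuples $(p_i)$ of nonzero vectors in the $\cO_i$. Since the $E_i$ are transverse, the equivariant map
\[s:P\to\C^S,\qquad (p_i)\mapsto(s_i/p_i)\]
is a submersion. The bundle $\cT=\ker(ds)/G$ over $X$ has real rank $2n$ and equals $TX$ away from $E$. Its sections are the \emph{logarithmic vector fields}. We regard them both as vector fields on $X$ and as invariant vector fields on $P$ that annihilate $s$.

An almost complex structure $J$ on $X$ is \emph{adapted} if it lifts to an invariant one on $P$ that is standard along the orbits and makes $s$ holomorphic. Equivalently, for any connections, $(\nabla s_i)^{0,1}$ is $s_i$ times a smooth form. The lift is unique and makes $\cT$ a complex bundle. Smooth families of adapted structures are understood to have smooth lifts.

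The tame adapted structures form a convex set. Indeed, fix a compatible $J_0$, and write $T_J^{0,1}$ as the graph of $A:T^{0,1}_{J_0}\to T^{1,0}_{J_0}$. Tameness means $\|A\|<1$, and adaptedness means that $\bar\partial_{J_0}s_i+\partial_{J_0}s_i\circ A$ is divisible by $s_i$.

On a Riemann surface $\Sigma$, let $J$ be a family of adapted structures, and let $Y$ be a one-form with values in logarithmic vector fields. Consider the equation
\begin{equation}\label{CR}
(du-Y)^{0,1}=0,\qquad u:\Sigma\to X.
\end{equation}
For a local lift $\tilde u$ of a solution to $P$, the form $(d\tilde u-Y)^{0,1}$ is vertical. It defines Cauchy--Riemann operators on the bundles $u^*\cO_i$, whose holomorphic frames are the lifts solving \eqref{CR} in $P$. Since $ds$ is complex linear and annihilates $Y$, each section $u^*s_i$ is holomorphic.

We use $\LL$ also for the union of its members. For $E$ disjoint from $\LL$, let $\Symp(E)$ be the space of symplectic forms $\omega+d\alpha$, with $\alpha=0$ near $\LL$, for which $E$ is a normal crossing divisor. A \emph{regularization} \cite{TMZ} is a compatible collection of tubular neighborhoods of the $E_I$, modeled on sums $\bigoplus_{i\in I}N_i$ of Hermitian line bundles with connection. In these neighborhoods the form is the pullback of its restriction to $E_I$ plus $\frac12\sum_i d(\rho_i\theta_i)$, where $\rho_i$ is the squared norm and $\theta_i$ the connection form. A regularization restricts to one for any subfamily of $E$.

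\begin{theorem}[{\cite[Theorem 2.13]{TMZ}}]\label{TMZ}
Every path component of $\Symp(E)$ contains a form with a regularization. Any two regularized forms in the same component are joined by a smooth path of regularized forms in that component.
\end{theorem}

A regularization provides defining sections, namely the tautological sections of the pullbacks of the $N_i$, extended by the trivializations they define. It also provides a compatible adapted $J$. Near $E_i$, the vertical plane of $N_i$ is the symplectic orthogonal of $\ker\nabla s_i$, and these planes are mutually orthogonal near the crossings. Choose a metric that, near each $E_i$, is the Hermitian one on this plane and makes it perpendicular to $\ker\nabla s_i$. The polar decomposition gives $J$. The conditions on the metric are convex, so this works in families with prescribed ends, and $J$ can be prescribed near $\LL$.

\subsection{Stabilizing systems}

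\begin{definition}\label{system}
A \emph{stabilizing system} for $\LL$ consists of a form $\omega'$ in the path component of $\omega$ in $\Symp(D)$, and a family $H=\{H_j\}_{j\in Q}$ disjoint from $\LL$, such that:
\begin{enumerate}
\item $\omega'\in\Symp(D\cup H)$.
\item $Q$ is partitioned into groups of $2n+1$, and the hypersurfaces in a group are homologous.
\item $\omega'=\sum_jw_j\kappa_j+d\eta$, where $w_j>0$, the $\kappa_j$ are Thom forms on tubular neighborhoods of the $H_j$ that avoid a neighborhood of $\LL$, and $\eta$ is exact on each $L\in\LL$.
\end{enumerate}
A \emph{subsystem} is a union of groups that is itself a system, with its own weights $w_j$.
\end{definition}

The union of two systems with the same form is a system if it satisfies (1), since we can average the identities in (3).

\begin{lemma}\label{stab}
Let $(\omega',H)$ be a system, and let $u:S^2\to X$ solve \eqref{CR} for the divisor $D\cup H$.
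\begin{enumerate}
\item $\deg u^*\cO_j\ge0$ for all $j\in Q$.
\item Suppose that $Y=0$, that $J$ is constant and $\omega'$-tame, and that $u$ is nonconstant. Then at least three distinct points of $S^2$ are isolated zeros of sections $u^*s_j$ with $j\in Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
At most $n$ hypersurfaces pass through any point. So in each group some $u^*s_j$ is not identically zero, which proves (1). In (2) the area is positive, so some group has positive degree. Suppose that $m$ of its members contain the image. Each of the other $2n+1-m$ members gives an isolated zero, and one point can serve at most $n-m$ of them. Since $2n+1-m>2(n-m)$, two points do not suffice.
\end{proof}

\subsection{Existence of stabilizing systems}

We use Donaldson's method \cite{Do} in the following form. Let $Z$ be a closed manifold with a continuous family of compatible pairs $(\omega_t,J_t)$, $t\in[0,1]$. Consider direct sums of Hermitian line bundles with connections, continuous in $t$, whose curvatures are $-2\pi iN\omega_t+O(1)$ in every $C^r$ norm as $N\to\infty$. Measure sections in the metric $N\omega_t(\cdot,J_t\cdot)$.

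A sequence of sections is \emph{asymptotically holomorphic} if its covariant derivatives of every order $r\ge0$ are $O(1)$, and those of its $\bar\partial$ are $O(N^{-1/2})$. It is \emph{uniformly transverse} if, for some $\epsilon>0$ independent of $N$ and $t$, its derivative has a right inverse of norm less than $1/\epsilon$ wherever its norm is at most $\epsilon$.

\begin{theorem}[{\cite[Theorems 1.1 and 3.2]{Au}}]\label{Auroux}
Given $\delta>0$ and asymptotically holomorphic sections, continuous in $t$, there are for large $N$ uniformly transverse asymptotically holomorphic sections, continuous in $t$, within $C^1$ distance $\delta$ of them.
\end{theorem}

\begin{prop}\label{exist}
Every family $\LL$ in general position has a stabilizing system. If $(\omega_0,H^0)$ and $(\omega_1,H^1)$ are systems with regularizations, there is a smooth path of systems $(\omega_t,V_t)$ such that $(\omega_0,H^0\cup V_0)$ and $(\omega_1,H^1\cup V_1)$ are systems.
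\end{prop}

\begin{proof}
We prove the second statement. The same argument, with $H^0=H^1=\emptyset$ and a regularized form in $\Symp(D)$, proves the first.

By Theorem \ref{TMZ}, choose a path $\omega_t=\omega+d\alpha_t$ in $\Symp(D)$, with compatible $J_t$ preserving $D$, such that $J_0$ also preserves $H^0$ and $J_1$ preserves $H^1$. Near $\LL$, take $J_t$ independent of $t$. We may assume that it is standard near each double point of $\LL$, in a Darboux chart in which the two branches are $\R^n$ and $i\R^n$.

\emph{Line bundles.} On a regular neighborhood $U$ of $\LL$, choose a primitive $\vartheta$ of $\omega$ that restricts to zero on each $L\in\LL$. The pair $(\omega,\vartheta)$ defines a class $[\omega]\in H^2(X,U;\R)$. The class $N[\omega]$ lies in the interior of a cube of side $2$ in the integral lattice. So it is a convex combination of the vertices, with positive coefficients.

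Each vertex is represented by $(N\omega_t+\beta,N\vartheta)$, where $\beta$ is closed, vanishes on $U$, and is bounded in every $C^r$ independently of $N$. It therefore gives a Hermitian line bundle with curvature $-2\pi i(N\omega_t+\beta)$, and a unit section $\sigma$ over $U$ with $\nabla\sigma=-2\pi iN\vartheta\,\sigma$. Take $2n+1$ copies of each of these bundles, and index them by $j$. Their number is independent of $N$.

\emph{Gaussian extensions.} For a closed submanifold $Z\subset X$ and a section $\varsigma$ over $Z$, put
\[\tilde\varsigma(\exp_zv)=\chi(|v|)\,e^{-\pi N\gamma|v|^2}\,\Pi_v\varsigma(z).\]
Here $v$ is normal to $Z$, $|v|$ is its unscaled length, $\Pi_v$ is parallel transport along the geodesic, and $\chi$ is a fixed cutoff with small support. This section is asymptotically holomorphic in two cases:
\begin{itemize}
\item $Z$ is Lagrangian, $\varsigma$ is a parallel unit section, and $\gamma=1$;
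\item $Z$ is $J_t$-complex, $\varsigma$ is asymptotically holomorphic, and $\gamma=\frac12$.
\end{itemize}
Indeed, in the flat models the formula takes such sections to holomorphic ones. After rescaling, the deviation from the flat model is $O(N^{-1/2})$ times a polynomial in $\sqrt N|v|$, which the Gaussian absorbs. In the second case we also have $\|\tilde\varsigma\|_{C^1}\le C\|\varsigma\|_{C^1}$, with $C$ independent of $N$.

\emph{Sections.} As in \cite{AGM,CW}, start with $s_j=\sum_{L\in\LL}\widetilde{\sigma|_L}$. The summand for $L$ equals $\sigma$ on $L$. On another branch it is supported near the double points, where the standard chart shows that it is a nonnegative multiple of $\sigma$. Thus $s_j/\sigma\ge1$ on $\LL$.

For each stratum $D_I$, including $X$, and each set $Q_0$ of indices, apply Theorem \ref{Auroux} to $(s_j)_{j\in Q_0}$ restricted to $D_I$. Extend the perturbation to $X$ by the Gaussian formula. Uniform transversality is $C^1$-open, so these finitely many steps can be performed in succession, each small enough to preserve the earlier ones. Then repeat the procedure at $t=0$ for the strata of $D\cup H^0$, and at $t=1$ for those of $D\cup H^1$. These last perturbations are small enough to be absorbed in the path. We make the path smooth, and keep the total perturbation below $1$ in $C^0$.

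Let $V_t$ be the family of zero sets. At a point of any stratum, the $\nabla s_j$ are uniformly transverse to the complex tangent spaces of the old strata, and are complex linear up to $O(N^{-1/2})$. For large $N$, deforming them linearly to their complex linear parts keeps all intersections transverse and symplectic. This proves the normal crossing conditions.

Finally, $\operatorname{Re}(s_j/\sigma)>0$ on $\LL$. So the zero set of $s_j$ avoids $\LL$, and its dual class in $H^2(X,\LL;\R)$ is the chosen vertex. This gives conditions (2) and (3) of Definition \ref{system}.
\end{proof}

\section{Moduli Spaces of Polygons in $X\setminus D$}

Fix a system $(\omega',H)$ and put $E=D\cup H$ and $M=X\setminus E$. Fix defining sections for $E$ that admit an adapted $\omega'$-tame structure. All almost complex structures below are adapted and $\omega'$-tame.

\subsection{Perturbation data}

To compare different choices, we work in slightly greater generality than the definition requires. Take a finite set of objects $a$, each with a Lagrangian $L_a\in\LL$, repetitions being allowed. Fix a subsystem $Q'\subset Q$, and declare some objects to be \emph{reduced}. The indices in $Q\setminus Q'$ are \emph{passive}. The reduced objects will compute the theory of the subsystem. For the definition of $\cF_\lambda$ itself, no object is reduced.

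A \emph{Floer datum} for a pair $(a,a')$ is a family $J_t$, $t\in[0,1]$, together with a Hamiltonian $K$. If $L_a\ne L_{a'}$, then $K=0$. Otherwise $K$ is a small Morse function on $L_a$, pulled back to a Weinstein neighborhood and cut off where $\omega'=\omega$ in $M$. The chords are constant and nondegenerate. They are intersection points or critical points, and we call them \emph{generators}.

For $\ell\in\Z_{\ge0}^{Q\cup\{0\}}$, let $\Rb_{k,\ell}$ be the moduli space of stable discs with one outgoing and $k$ incoming boundary punctures, and $\ell_j$ numbered interior points of \emph{color} $j$. It has dimension $k-2+2|\ell|$. Points of color $0$ will be unconstrained. An object on the universal curve is \emph{smooth} if it is locally the restriction of a smooth object on the complex universal curve of the doubles. Label the boundary arcs by objects. The labeling is \emph{reduced} if all its objects are.

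A boundary node is \emph{idle} if the part that it cuts off from the output has no punctures, has a reduced label, and carries only passive points.

\begin{definition}
\emph{Perturbation data} assign to each $k$, $\ell$ and labeling a family $J$ and a one-form $Y$ with values in logarithmic vector fields. They are smooth on the universal curve minus the punctures and the non-idle boundary nodes, and satisfy:
\begin{itemize}
\item[(P1)] Near the punctures and the non-idle boundary nodes, $J=J_t$ and $Y=X_K\,dt$ in fiberwise strip coordinates $\tau+it$, where $(J_t,K)$ is the Floer datum of the adjacent labels.
\item[(P2)] Over a face of $\Rb_{k,\ell}$ with a non-idle node, the data are those of the two parts. In each part the points of each color are renumbered in their original order.
\item[(P3)] For a reduced labeling, the data are pulled back by the map that forgets the passive points and stabilizes.
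\end{itemize}
In (P3), if forgetting leaves an unmarked strip, we use the Floer datum. If it leaves an unmarked disc with one puncture, we omit this type altogether.
\end{definition}

Such data are constructed by induction on $\dim\Rb_{k,\ell}$, as in \cite[Section 9]{Se}. First choose data without passive points for the reduced labelings. Their pullbacks satisfy (P1) and (P2). Indeed, forgetting sends a non-idle boundary node to a node or a puncture, and a strip that it collapses there inherits the Floer datum. A part cut off by an idle node collapses to a boundary point, and the pullback is smooth at that node.

For the other labelings, the data prescribed by (P2) agree on intersections of faces, by induction. Extend the strip coordinates first, and then extend $J$ and $Y$ using convexity and partitions of unity.

For generators $x_0,\dots,x_k$, let $\cM_\ell(x_0;x_1,\dots,x_k)$ consist of a smooth marked disc and a solution $u$ of \eqref{CR} on it, with boundary on the labeling Lagrangians and with limits $x_0,\dots,x_k$. We require that $u$ avoid $D$, and that $u^*s_j$ vanish exactly at the points of color $j$, simply, for each $j\in Q$. For $k=1$ and $\ell=0$, we take nonconstant Floer strips in $M$ modulo translation. The virtual dimension is
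\begin{equation}\label{vdim}
\vdim u=\operatorname{ind}(u^*\cT)+k-2+2|\ell|,
\end{equation}
where $\operatorname{ind}$ is the index of a Cauchy--Riemann operator with the given boundary and asymptotic conditions.

Choose primitives of $\eta$ on the members of $\LL$. Stokes' theorem gives
\begin{equation}\label{area}
\omega(u)=\omega'(u)=w\cdot\ell+\mathcal A(x_0)-\sum_{i\ge1}\mathcal A(x_i),\qquad w\cdot\ell=\sum_{j\in Q}w_j\ell_j.
\end{equation}
Here $\mathcal A(x)$ is the difference of the two primitives at $x$. It is zero if the two Lagrangians coincide.

\subsection{Logarithmic maps}\label{logmaps}

Let $\Sigma$ be a stable marked curve with exactly one disc component $v_0$, and let $\mathsf N$ be its set of nodes. We regard its components as a tree rooted at $v_0$. Choose a holomorphic coordinate $z_{v_0}$ on the disc. On each sphere $v$, choose an affine coordinate $z_v$ with $\infty$ at the node toward the root, and a non-special point $q_v$. These choices can be made smoothly on countably many open sets covering each stratum of $\Rb_{k,\ell}$.

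A \emph{type} $\Gamma$ consists of such a stratum and integers $d_{v,i}$, one for each sphere $v$ and each $i\in S$. Put
\[\cB_i=\cO_\Sigma\Big(\sum_v d_{v,i}\,q_v\Big).\]
For a node $e$, let $B_e$ be the tree of spheres beyond it, and set
\begin{equation}\label{me}
m_{e,i}=\#\{\text{points of color $i$ on }B_e\}-\sum_{v\subset B_e}d_{v,i}.
\end{equation}
There are no points whose color is a component of $D$.

Define rational functions on the components by
\[g_{v,i}=\gamma_{v,i}\,(z_v-q_v)^{-d_{v,i}}\prod_y(z_v-y)\prod_e(z_v-p_e)^{m_{e,i}}.\]
Here $y$ runs over the points of color $i$ on $v$, and $p_e$ over the nodes of $v$ that lead away from the root. On $v_0$, the first two factors are omitted. On a sphere attached at $e$, the constant $\gamma_{v,i}$ is the leading Laurent coefficient at $p_e$ of the function on the preceding component. Thus $g_{v,i}\sim\gamma_{v,i}z_v^{m_{e,i}}$ at infinity.

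Write $e\le v$ if $e$ lies between $v_0$ and $v$. Let $C_\Gamma$ be the set of tuples $(c_{v,i})$ of complex numbers of the form
\begin{equation}\label{monomial}
c_{v,i}=\lim_{\nu\to\infty}\prod_{e\le v}\zeta_{e,\nu}^{m_{e,i}}
\end{equation}
for some sequence $\zeta_\nu\in(\C^*)^{\mathsf N}$ tending to $0$.

\begin{lemma}\label{toric}
If $\mathsf N\neq\emptyset$, then $C_\Gamma$ is algebraic, of complex dimension at most $|\mathsf N|-1$. For $c\in C_\Gamma$, the functions $c_{v,i}g_{v,i}$ form a holomorphic section $f_i$ of $\cB_i$.
\end{lemma}

\begin{proof}
The graph of the monomial map in \eqref{monomial} is an irreducible variety of dimension $|\mathsf N|$. The set $C_\Gamma$ is the intersection of its closure with $\{\zeta=0\}$, which is a proper closed subvariety of that closure.

Let $e$ join $v$ to the next component $v'$. If $m_{e,i}>0$, then $c_{v',i}=0$ and $g_{v,i}(p_e)=0$. If $m_{e,i}<0$, then $c_{v,i}=0$ and $g_{v',i}(\infty)=0$. If $m_{e,i}=0$, then $c_{v,i}=c_{v',i}$ and $g_{v,i}(p_e)=g_{v',i}(\infty)$. In every case $f_i$ is continuous at $e$.
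\end{proof}

\begin{definition}
A \emph{logarithmic map} of type $\Gamma$ consists of $\Sigma$, a point $c\in C_\Gamma$, a continuous map $u:\Sigma\to X$ that solves \eqref{CR} with the boundary and asymptotic conditions, and holomorphic isomorphisms
\[\phi_i:\cB_i\to u^*\cO_i\qquad\text{with}\qquad\phi_i(f_i)=u^*s_i.\]
For a reduced labeling, we require $u$ to be constant on the spheres that collapse when the passive points are forgotten.
\end{definition}

If $\mathsf N=\emptyset$, these are exactly the elements of $\cM_\ell$.

In local holomorphic frames of the $\cB_i$, the pair $(u,\phi)$ is a map $\tilde u$ to $P$ that solves \eqref{CR} and satisfies $s\circ\tilde u=f$. Since $s$ is a submersion, the constraint $s\circ\tilde u=f$ defines a smooth submersion over each component of $\Sigma$, with vertical tangent bundle $\cT$. Near the boundary it is the product with fiber $M$. For any section of it, $(d\tilde u-Y)^{0,1}$ takes values in $\ker ds$, because $f$ is holomorphic.

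Logarithmic maps are therefore the zeros of an ordinary Fredholm section on a Banach manifold of $W^{1,p}$ sections, $p>2$, that match at the nodes. The linearization is a real Cauchy--Riemann operator on $u^*\cT$. The parameters are $\Sigma$ and $c$, where we split $C_\Gamma$ into finitely many manifolds.

Define $\vdim u$ by \eqref{vdim} for nodal $\Sigma$ too. The curve $\Sigma$ varies in a stratum of real codimension $2|\mathsf N|$. By Lemma \ref{toric},
\begin{equation}\label{codim}
\text{if $\mathsf N\ne\emptyset$, the index of the parametrized problem is at most }\vdim u-2.
\end{equation}

\subsection{Compactness}

\begin{prop}\label{compact}
Every sequence $u_\nu$ in $\cM_\ell(x_0;x_1,\dots,x_k)$ has a subsequence that converges to a tree of pieces joined at generators. Each piece is a nonconstant Floer strip in $M$, or a logarithmic map for its own perturbation datum. If there are $r$ pieces, their virtual dimensions add up to $\vdim u_\nu-(r-1)$.
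\end{prop}

\begin{proof}
\emph{Step 1: the limit in $X$.} The area is fixed by \eqref{area}. On the regions in (P1), the energy $\frac12\int|du_\nu-Y|^2$ differs from the area by the integral of $\pm d(K(u_\nu)\,dt)$, which is bounded. Elsewhere $Y$ has bounded $L^2$ norm, so the Cauchy--Schwarz inequality bounds the total energy.

A subsequence therefore converges to a stable map $u:\Sigma\to X$, which may have extra spheres, discs and Floer strips. A boundary node of $\Sigma$ is either a breaking at a generator, or an \emph{ordinary} node mapped to a Lagrangian.

Away from the nodes, the sections $u_\nu^*s_i$ and their Cauchy--Riemann operators converge smoothly. Hurwitz's theorem shows that, on each component, $u^*s_i$ either vanishes identically, or vanishes only at interior nodes and, simply, at the points of color $i$. Put $d_{v,i}=\deg(u|_v)^*\cO_i$. In the second case, the order of $u^*s_i$ at a node $e$ leading away from the disc is $m_{e,i}$. This follows by counting the zeros of $u_\nu^*s_i$ inside a small circle around $e$.

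\emph{Step 2: there are no ordinary boundary nodes.} Such a node cuts off a part $B$ without punctures. Either $B$ has no marked points, or it lies over an idle part and has only passive points. Its intersection number with $H_j$ is its number of points of color $j$. Definition \ref{system}(3), applied to $Q'$, shows that $B$ has area zero. Applied to $Q$, it then shows that $B$ has no marked points. So $u|_B$ is holomorphic for a constant $J$ and has zero area. It is constant, which contradicts stability.

Thus $\Sigma$ is a tree of pieces, each consisting of one disc and some spheres. By (P1) and (P2), each piece solves the equation for its own datum.

\emph{Step 3: collapsed spheres are constant.} In a given piece, call a marked point \emph{active} unless the labeling of the piece is reduced and the point is passive. Consider the spheres that collapse when we stabilize using only the active points. On each of them $Y=0$ and $J$ is constant.

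Suppose that one of them is nonconstant, and choose such a sphere $v$ farthest from the disc. At most two special points of $v$ are active points, or nodes leading to active points or to the disc. Beyond any other node $e$ of $v$, there are only collapsed spheres, and $u$ is constant on them. Hence $m_{e,j}=0$ for all active colors $j$. By Step 1, the sections $u^*s_j$ of active colors have isolated zeros at no more than two points of $v$. This contradicts Lemma \ref{stab}(2), applied to $Q$ or to $Q'$.

In particular, a sphere with fewer than three special points would be constant, so there is none. Each piece is thus an unmarked Floer strip in $M$, or has a stable domain.

\emph{Step 4: the isomorphisms $\phi_i$.} Fix a piece with stable domain and an index $i$, which we drop from the notation. Choose a global coordinate $z=z_{v_0}$ on the domains of the $u_\nu$ in which they converge to $u|_{v_0}$. Let $U$ be a closed disc in the interior of $v_0$ that surrounds all its interior special points. The spheres arise from affine rescalings
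\[z_v=p_{e,\nu}+\zeta_{e,\nu}z_{v'},\qquad p_{e,\nu}\to p_e,\quad\zeta_{e,\nu}\to0,\]
where $e$ joins $v$ to the next component $v'$.

Let $q_{v,\nu}\in U$ be the point where $z_v=q_v$. Let $y_\nu$ run over the points of color $i$ in $U$. The function
\[F_\nu=\prod_{y_\nu}(z-y_\nu)\prod_{v\ne v_0}(z-q_{v,\nu})^{-d_v}\]
is a holomorphic section of $\cB_\nu=\cO_U(\sum d_vq_{v,\nu})$. Substituting the rescalings one at a time gives, on each component $v$,
\begin{equation}\label{Flimit}
F_\nu\Big/\prod_{e\le v}\zeta_{e,\nu}^{m_e}\longrightarrow g_v.
\end{equation}
The sections $F_\nu$ and $u_\nu^*s$ have the same zeros in $U$. So there is a holomorphic isomorphism $\phi_\nu:\cB_\nu\to u_\nu^*\cO$ with $\phi_\nu(F_\nu)=u_\nu^*s$. It converges on $\partial U$. We claim that it converges on every component, and that the limits form an isomorphism over the nodal curve.

The bundles $\cB$ and $u^*\cO$ have the same degree on each sphere. Choose a smooth isomorphism $\psi$ between them that, near each node, sends the section $1$ to the pullback of a fixed local frame of $\cO$. Extend it to isomorphisms $\psi_\nu$ over $U$ that converge to $\psi$ and have the same form on the necks. Since $U$ is a disc, we can write $\phi_\nu=e^{h_\nu}\psi_\nu$, with $h_\nu$ converging on $\partial U$. Then
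\[\bar\partial h_\nu=\theta_\nu:=-\psi_\nu^{-1}\bar\partial\psi_\nu.\]
The forms $\theta_\nu$ converge smoothly away from the nodes.

On a neck, $|\theta_\nu|\le C(|du_\nu|+|Y|)$. In the cylindrical metric, the right side is at most $Ce^{-\delta\rho}$, where $\rho$ is the distance to the ends of the neck and $0<\delta<1$. For $Y$ this follows from smoothness on the universal curve. For $du_\nu$ it is the usual estimate for long cylinders of small energy \cite[Lemma 4.7.3]{MS}, applied to the graph.

Cut each neck in the middle, and write $\theta_\nu=\sum_v\theta_{v,\nu}$ accordingly. In the coordinate $z_v$, the form $\theta_{v,\nu}$ is uniformly $O(|z_v-p_{e,\nu}|^{\delta-1})$ near each finite node, and $O(|z_v|^{-1-\delta})$ near infinity. Hence it converges in $L^p(\C)\cap L^{p'}(\C)$, for $p'<2<p$ close to $2$.

By H\"older's inequality, the Cauchy transform maps this space boundedly to the continuous functions that vanish at infinity. On $(0,1)$-forms it commutes with affine changes of coordinate. So the transforms $h_{v,\nu}$ of the $\theta_{v,\nu}$ converge uniformly, in the coordinate $z_v$, to such functions $h_v$. On any other component, $h_{v,\nu}$ converges to a constant, namely the value of $h_v$ at the node leading to that component.

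The difference $h_\nu-\sum_vh_{v,\nu}$ is holomorphic on $U$ and converges on $\partial U$, so it converges uniformly. Therefore $h_\nu$ converges, away from the nodes, to a function $h$ that is continuous on the nodal curve. This proves the claim, with $\phi=e^h\psi$. Outside $U$, define $\phi$ by $\phi(g_{v_0})=u^*s$.

Now $F_\nu=\phi_\nu^{-1}(u_\nu^*s)$ converges on every component. By \eqref{Flimit}, the limits \eqref{monomial} exist and $\phi(f)=u^*s$. The same parameters $\zeta_{e,\nu}$ serve for all $i$, so $c\in C_\Gamma$, and the piece is a logarithmic map.

The dimension formula follows from \eqref{vdim} and the additivity of the index.
\end{proof}

\subsection{Transversality}

Perturbation data are \emph{regular} if all Floer strips in $M$, and all logarithmic maps of all types, are regular points of their parametrized Fredholm problems.

Adapted structures and logarithmic vector fields for $E$ are also adapted and logarithmic for
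\[E'=D\cup\bigcup_{j\in Q'}H_j.\]
So, by (P3), the reduced objects carry perturbation data for the subsystem.

\begin{prop}\label{transv}
Regular data exist, with all almost complex structures in a prescribed $C^0$ neighborhood of a given one. They can be chosen so that the data of the reduced objects are also regular for the subsystem. If no object is reduced, regular data given on disjoint sets of objects extend to regular data on all objects.
\end{prop}

\begin{proof}
We first vary the families $J_t$ of the Floer data on compact subsets of $M$. Then, at each stage of the induction, we vary $Y$ outside fixed small neighborhoods of the punctures and boundary nodes. We use a Banach space of variations that vanish to infinite order over the boundary faces. For reduced labelings, the variations are made before pulling back. This preserves (P1)--(P3).

There are countably many types. By the Sard--Smale theorem, it suffices to show that the linearization is surjective once these variations are included. Working outward from the disc, it is enough to check this on the disc, and on each sphere for sections that vanish at the node toward the root. There are three cases.
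\begin{itemize}
\item On a component that does not collapse, we can vary $Y$ on an open set without affecting the other components. The variation can take arbitrary values in $\cT$. An element of the cokernel therefore vanishes on an open set, and so vanishes identically by unique continuation.
\item On a collapsed sphere, the map is constant and the operator is $\bar\partial$ on a trivial bundle. It is surjective, since $H^1(\mathbb{CP}^1,\cO(-1))=0$.
\item The disc may be a nonconstant strip carrying the Floer datum, possibly with passive points. It lies in $M$ outside a finite set, and its regular points in the sense of \cite{FHS} are open and dense. The usual variation of $J_t$ near these points shows that an element of the cokernel vanishes; see also \cite[Section 8]{Se}.
\end{itemize}
This proves the first assertion. The last follows too, since the labelings drawn from one set of objects are closed under passing to faces.

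Now consider a logarithmic map for the subsystem, and let $\cT'$ be the logarithmic tangent bundle of $E'$. Our variations take values only in the image of $\cT\to\cT'$. This makes no difference on the disc, which lies generically in $M$.

On a sphere, let $I$ be the set of passive $j$ such that $H_j$ contains the image. The derivatives of the $s_j$ give an exact sequence
\[0\to W\to u^*\cT'\to\bigoplus_{j\in I}u^*\cO_j\to0.\]
At a generic point of the sphere, $W$ is the image of $\cT$. Linearize the identity $\bar\partial(s_j\circ\tilde u)=ds_j((d\tilde u-Y)^{0,1})$, which holds for all maps $\tilde u$ to $P$. The result shows that the linearized operator preserves $W$, and induces the Cauchy--Riemann operators of the $u^*\cO_j$ on the quotient.

The first case above gives surjectivity on $W$. By Lemma \ref{stab}(1), each $u^*\cO_j$ has nonnegative degree, so its $H^1$ vanishes after twisting by $\cO(-1)$. This gives surjectivity on the quotient. Regularity for the subsystem is therefore also a generic condition.
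\end{proof}

\begin{cor}\label{lowdim}
For regular data, the part of $\cM_\ell(x_0;x_1,\dots,x_k)$ of virtual dimension $0$ is finite. The part of virtual dimension $1$ is a one-manifold, which is compactified by adding the pairs of rigid solutions joined at a generator.
\end{cor}

\begin{proof}
By regularity and \eqref{codim}, every piece in Proposition \ref{compact} has $\vdim\ge0$, and a piece containing a sphere has $\vdim\ge2$. So the limits contain no spheres, and have at most two pieces. Conversely, two regular rigid solutions glue along their strip-like ends to give exactly one end of the moduli space. The glued maps still avoid $D$ and meet $H$ in the prescribed way, since these conditions are open.
\end{proof}

\begin{lemma}\label{forget}
Choose data as in Proposition \ref{transv}. For a reduced labeling, forgetting the passive points maps rigid solutions onto rigid solutions for the subsystem. This map preserves signs, and each fiber has $\prod_{j\in Q\setminus Q'}\ell_j!$ elements.
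\end{lemma}

\begin{proof}
Let $u$ be a rigid solution for the subsystem. For passive $j$, the section $u^*s_j$ is holomorphic and has finitely many zeros. Mark them, with multiplicity. This does not change the virtual dimension.

Suppose that some marked points now coincide. At each such point attach a constant sphere, and place those marked points on it. The result is a logarithmic map with $d_{v,i}=0$, where $c_{v,i}$ is $0$ if the sphere carries the color $i$ and is $1$ otherwise. It has a node and virtual dimension $0$, which contradicts \eqref{codim}.

So the marked points are distinct, and each numbering of the new ones gives a rigid solution for $E$. The new points and their constraints contribute complex vector spaces, identified by a complex linear isomorphism. Hence the signs agree.
\end{proof}

\section{Floer Homology}

\subsection{The filtered category}

Choose regular data. Let $\hom(a,a')$ be the $\Lambda$-vector space spanned by the generators of the pair $(a,a')$. With $\ell!=\prod_{j\in Q\cup\{0\}}\ell_j!$, define
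\begin{equation}\label{mk}
\m_k(x_k,\dots,x_1)=\sum_{x_0,\ell}\frac{(-\lambda)^{\ell_0}}{\ell!}\sum_u\pm T^{\omega(u)}x_0,
\end{equation}
where $u$ runs over the rigid elements of $\cM_\ell(x_0;x_1,\dots,x_k)$. These are smooth polygons, and the interior points and their constraints are complex oriented. So the grading and the signs are the usual ones \cite[Sections 11--12]{Se}, \cite{PS}.

By \eqref{area}, in the basis $T^{\mathcal A(x)}x$ the weight $T^{\omega(u)}$ becomes $T^{w\cdot\ell}$. The sum therefore converges, with exponents in a discrete monoid. Also $\m_0\equiv0$ modulo $\Lambda_+$, because $k=0$ forces $\ell\ne0$.

The $A_\infty$ relations follow from Corollary \ref{lowdim}. By (P2), a pair of rigid solutions with $\ell'+\ell''=\ell$ occurs once for each way of distributing the numbered points between them. There are $\ell!/(\ell'!\,\ell''!)$ ways, which matches the denominators in \eqref{mk}. We have thus defined a filtered category. The basis of $\hom(a,a)$ is not rescaled, so the branes do not depend on the weights $w_j$.

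\begin{lemma}\label{reduction}
The reduction is cohomologically unital, and its $\hom(a,a)$ has cohomology $H^*(L_a;\Q)$. The unit is the count of discs with one puncture, one point of color $0$, and no other points. Two objects are isomorphic in the cohomology of the reduction if their Lagrangians are equal, or Hamiltonian isotopic in $M$.
\end{lemma}

\begin{proof}
The reduction counts solutions with $\ell=0$, and these lie in $M$. By Definition \ref{system}(3), $\omega'$ has a primitive on $M$ for which the Lagrangians are exact. Steps 1--3 of Proposition \ref{compact} apply to any compact family of unmarked surfaces with data of our kind. They show that no bubbles form and that limits stay in $M$.

This replaces the maximum principle in the construction of the exact Fukaya category \cite[Sections 8--12]{Se}. The assertions are the standard properties of that category: the existence of units, the Piunikhin--Salamon--Schwarz isomorphism, and invariance under compactly supported Hamiltonian isotopies.
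\end{proof}

The following algebraic lemma is close to results in \cite{Fu,PS}. We include its short proof.

\begin{lemma}\label{transfer}
Consider a filtered category whose reduction is cohomologically unital. Its category of branes is cohomologically unital. If a cocycle $f_0\in\hom(a,a')$ of the reduction represents an isomorphism, then for every brane $b$ on $a$ there are a brane $b'$ on $a'$ and an isomorphism $f:(a,b)\to(a',b')$ lifting $f_0$.
\end{lemma}

\begin{proof}
Bars denote the reduction. Start with $b'=0$ and $f=f_0$, and proceed by induction along a discrete monoid that contains all exponents of the category and of $b$.

Suppose that the curvature of $b'$ and the differential of $f$ both vanish below order $T^\epsilon$. Let $o$ and $p$ be their coefficients of $T^\epsilon$. The $A_\infty$ relations give
\[\bar\m_1o=0,\qquad\bar\m_1p\pm\bar\m_2(o,f_0)=0.\]
So $(o,p)$ is a cocycle in the cone of $\bar\m_2(\cdot,f_0):\overline{\hom}(a',a')\to\overline{\hom}(a,a')$. This cone is acyclic. Adding $T^\epsilon(x,y)$ to $(b',f)$ changes $(o,p)$ by the cone differential of $(x,y)$, so we can cancel it. In the limit, $b'$ is a brane and $f$ is closed.

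Composition with $f$ is a quasi-isomorphism modulo $\Lambda_+$. The complexes are finitely generated and free over $\Lambda_0$, so it is a quasi-isomorphism on all morphism complexes of branes.

Take $a'=a$, and let $f_0$ represent the unit. There is then a cohomology class $e$ with $fe=f$. For every class $x$ with target $(a,b)$ we have $fex=fx$, and hence $ex=x$. So $e$ is a left unit. The opposite category supplies a right unit, and the two coincide. For general $f_0$, Yoneda's lemma now shows that $f$ is an isomorphism.
\end{proof}

\subsection{Independence of choices}

To define $\cF_\lambda(\LL;X\setminus D)$, choose a system by Proposition \ref{exist}. Deform its form within $\Symp(D\cup H)$ to a regularized one, and use the resulting defining sections. Take one object for each member of $\LL$, with none reduced, and choose regular data.

We say that two such categories are \emph{equivalent} if their categories of branes are related as in Theorem \ref{thm1}(1).

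\begin{prop}\label{indep}
Any two sets of choices give equivalent categories.
\end{prop}

\begin{proof}
\emph{(a) Perturbation data.} Fix the form and the defining sections. As in \cite[Section 10a]{Se}, take two copies of each object, and extend the two given sets of data by Proposition \ref{transv}. Both categories are full subcategories of the resulting one. By Lemmas \ref{reduction} and \ref{transfer}, each brane on one copy is isomorphic to a brane on the other. So both inclusions induce quasi-equivalences on branes.

\emph{(b) Paths of systems.} Let $s_t:P\to\C^S$ be a smooth path of defining sections, possibly for moving divisors. Since each $s_t$ is an equivariant submersion, there are invariant vector fields $\xi_t$ with $ds_t(\xi_t)=-\partial_ts_t$. We can take them vertical near $\LL$. Their flow makes the path constant. It covers an isotopy that preserves $D$ and is the identity near $\LL$, so it does not change the areas of polygons.

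Given a path of systems, use this first to make $H$ constant. Then apply Theorem \ref{TMZ} to obtain a path of regularized forms, and use the flow again to make the defining sections constant. We are left with a path $\omega_t$, each member of which tames some adapted structure.

For a given $t_0$, choose regular data whose almost complex structures all lie close to one such structure for $\omega_{t_0}$. They are tamed by $\omega_t$ for $t$ near $t_0$. Both $\omega_t$ near $\LL$ and the areas of polygons are independent of $t$, so these data define the same category for all such $t$. By (a), the equivalence class is locally constant in $t$, and hence constant. In particular, it does not depend on the regularization.

\emph{(c) Subsystems.} Let $Q'\subset Q$ be a subsystem. Regularize the whole system, which also regularizes the subsystem. Take two copies of each object, and declare one of them reduced. Choose data as in Proposition \ref{transv}.

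The unreduced objects span the category of $Q$. By Lemma \ref{forget} and the factors $1/\ell!$ in \eqref{mk}, the reduced objects span the category of $Q'$, formed with data that are regular for $Q'$. The two filtered structures on it differ only by rescaling generators between distinct Lagrangians, which does not affect branes. We conclude as in (a).

\emph{(d) The general case.} Given two regularized systems, Proposition \ref{exist} provides a chain
\[H^0\ \subset\ H^0\cup V_0\ \supset\ V_0\ \sim\ V_1\ \subset\ H^1\cup V_1\ \supset\ H^1,\]
in which $\sim$ is a path of systems. Apply (b) and (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
A system for $\LL$ is a system for every subfamily. Thus (1) follows from Lemma \ref{transfer} and Proposition \ref{indep}. Item (2) holds because the generators are the intersection points.

For (3), use Lemma \ref{reduction}. The differential of a brane agrees with that of the reduction modulo $T^\delta$, for some $\delta>0$. Filtering by the submodules $T^{p\delta}\Lambda_0$, $p\in\Z$, gives the stated first page. A finitely generated free complex over the valuation ring $\Lambda_0$ is a direct sum of copies of $\Lambda_0$ and of complexes $\Lambda_0\xrightarrow{T^\epsilon}\Lambda_0$. So the spectral sequence degenerates at a finite page and converges to $HF$.

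For (4), let $L_t$ be a Hamiltonian isotopy from $L$ to $L'$. For each $t$, choose a system for the single Lagrangian $L_t$. Choose also a Weinstein neighborhood $U_t$ of $L_t$ that avoids the tubular neighborhoods of the $H_j$. We take it so small that the one-forms $\alpha$ in the path from $\omega$ to $\omega'$ vanish on it. This system is then a system for every family of exact graphs in $U_t$.

By compactness of $[0,1]$, there are Lagrangians $L=L^0,L^1,\dots,L^r=L'$ such that each consecutive pair consists of exact graphs in some $U_t$. After a small Hamiltonian perturbation of the intermediate ones, these Lagrangians and the members of $\LL$ form a family $\LL^+$ in general position.

Compute the category of $\{L^i,L^{i+1}\}$ with the system of the corresponding $U_t$. The two Lagrangians are Hamiltonian isotopic in $U_t\subset M$. By Lemmas \ref{reduction} and \ref{transfer}, every brane on $L^i$ is isomorphic to a brane on $L^{i+1}$. By (1), the same holds in the category of $\LL^+$, for any choices. Compose these isomorphisms, and restrict to $\LL$.
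\end{proof}

\subsection{The monotone case and applications}

Suppose that all labels of a polygon lie over $L$, or over exact graphs in a Weinstein neighborhood of $L$ of the kind used above. The generators are critical points of Morse functions, and so have degrees $|x|\in\{0,\dots,n\}$. The units and isomorphisms of Lemma \ref{reduction} have degree $0$. Projecting the boundary to $L$ turns the polygon into a class $\beta\in\pi_2(X\setminus D,L)$. For a rigid solution, Definition \ref{system}(3) and the index formula give
\begin{equation}\label{degree}
\omega(\beta)=w\cdot\ell,\qquad|x_0|=\sum_{i\ge1}|x_i|+2-k-\mu(\beta)-2\ell_0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}]
The Maslov index is even, because $L$ is oriented. By monotonicity and \eqref{degree}, $\mu(\beta)+2\ell_0\ge2$ whenever $\ell\neq0$. So on elements of degree $0$, the operations $\m_1$ and $\m_2$ agree with their reductions.

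Likewise $\m_0$ has degree $0$, and only two kinds of terms contribute to it. The first has $\mu(\beta)=2$ and $\ell_0=0$. The second has one point of color $0$ and no other points, and contributes $-\lambda e$, where $e$ is the unit of the reduction. Since $\m_1\m_0=0$ and $e$ spans the cocycles of degree $0$, we obtain
\[\m_0=(WT^{2c}-\lambda)\,e\]
for some $W\in\Q$. Define $\PO(L)=WT^{2c}$. It vanishes if there is no class of Maslov index $2$, and $b=0$ is a brane for $\lambda=\PO(L)$.

Every comparison in the proofs of Proposition \ref{indep} and Theorem \ref{thm1}(4) uses two objects $a,a'$ to which \eqref{degree} applies. Let $f_0\in\hom(a,a')$ be a cocycle of degree $0$ that represents an isomorphism in the reduction. Then $\m_1f_0=0$ exactly. There are no generators of degree $-1$, so the units act on $f_0$ strictly. The $A_\infty$ relation with the single input $f_0$ now reads
\[(W_a-W_{a'})\,T^{2c}f_0=0.\]
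Hence $W_a=W_{a'}$, and for $\lambda=\PO(L)$ the element $f_0$ is an isomorphism $(a,0)\to(a',0)$. So $\PO(L)$ is well defined and invariant under Hamiltonian isotopy, and all our equivalences match zero branes with zero branes.

Define $HF(L_0,L_1;X\setminus D)$ as the Floer homology of the zero branes on transverse Hamiltonian perturbations of $L_0$ and $L_1$. Given two transverse pairs in the same isotopy classes, choose a third pair in general position with each of them. The isomorphisms of zero branes identify the three groups. In the same way, $HF(L,L;X\setminus D)\cong HF((L,0),(L,0))$. The remaining claims follow from Theorem \ref{thm1}(2) and (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
First let $D$ be a normal crossing divisor, and take $\lambda=0$.

In case (1), \eqref{degree} shows that only $\ell=0$ contributes to the operations on $\hom(L,L)$. So $b=0$ is a brane, with Floer homology $H^*(L;\Q)\otimes\Lambda$. Apply Theorem \ref{thm1}(4) and (2).

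In case (2), \eqref{degree} makes $\hom(L,L)$ a $\Z$-graded algebra, with $T$ of degree $0$. We solve for $b$ of degree $1$ order by order. Each obstruction is a class in $H^2(L;\Q)=0$, so a brane $b$ exists.

The proof of Lemma \ref{transfer} respects this grading. Applied to the unit, it gives a closed element $f\neq0$ of degree $0$, which is an isomorphism from $(L,b)$ to a brane $(L,b')$ with $b'$ of degree $1$. This element is not exact, since there are no generators of degree $-1$. Hence $HF((L,b),(L,b))\ne0$. If $L'$ were disjoint from $L$, this would contradict Theorem \ref{thm1}(4) and (2).

Finally, let $X$ be K\"ahler and $D$ analytic. By Hironaka's theorem, a sequence of blowups with smooth centers over $D$ turns it into a simple normal crossing divisor, without changing the complement. The blowup has a K\"ahler form whose restriction to the complement is $\omega+i\partial\bar\partial\varphi$, with $\varphi$ supported in an arbitrarily small neighborhood of $D$. Choose this neighborhood disjoint from $L$ and from the support of the isotopy. The areas and Maslov indices of discs in the complement are unchanged, so the previous case applies.
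\end{proof}

\end{document}
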